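\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\title{The Sharp Constant in Online Bin Packing with Uniform Items}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Items of independent uniform sizes are packed into unit bins by an online algorithm which does not know when the list will end. Shor proved in 1986 and 1991 that the best possible expected waste after $n$ items has order $\sqrt{n\log n}$. We show that the optimal constant is $\sqrt{2/3}\,\pi^{-3/4}=0.3460\ldots$, and that algorithms which put at most two items in a bin cannot approach it. Both the algorithm and the matching lower bound are built from an adapted random field which behaves as a controlled diffusion in the logarithm of the scale. The two associated Bellman equations are solved explicitly.
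\end{abstract}

\section{Introduction}

We determine the leading term of the optimal waste in the classical average-case model of online bin packing. Items of independent sizes $s_1,s_2,\ldots$, uniform on $[0,1]$, arrive one at a time. Each must be placed at once, and for good, in a bin of capacity one. If $N_n$ bins are in use after $n$ items, the waste is $W_n=N_n-\sum_{i\le n}s_i$. Our result, Theorem \ref{thm:main}, is the identity
\begin{equation}\label{eq:main}
\inf_{\text{online algorithms}}\ \limsup_{n\to\infty}\frac{\E W_n}{\sqrt{n\log n}}
=\gamma:=\sqrt{\frac23}\;\pi^{-3/4}.
\end{equation}
Here $\log$ is the natural logarithm, and the precise definitions are in Section \ref{sec:problem}. We also show that an algorithm which never puts three items in one bin has upper limit at least $\gamma_2:=2^{-1/4}\pi^{-3/4}=0.3563\ldots>\gamma$.

The model is a basic example in the probabilistic analysis of algorithms; see the monograph of Coffman and Lueker \cite{CL}. The optimal offline packing wastes $\Theta(\sqrt n)$. Shor \cite{S86} related the online problem to the planar matching theorem of Ajtai, Koml\'os and Tusn\'ady \cite{AKT}, and deduced that no algorithm can keep its expected waste at $o(\sqrt{n\log n})$. The Best Fit rule wastes $\Theta(\sqrt n\log^{3/4}n)$, by Shor \cite{S86} and Leighton and Shor \cite{LS}. Later, Shor \cite{S91} found an algorithm with waste $O(\sqrt{n\log n})$. Thus the left side of \eqref{eq:main} is positive and finite. To our knowledge its value has not been determined.

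For neighbouring problems there has been more recent progress. Kanoria \cite{K21,K26} proved that dynamic matching on the line with $m$ supply units has optimal cost $\Theta(\log m/m)$. There too, time plays the role of a second dimension. For static matching in the plane, the constant for the quadratic cost was predicted by Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS} and established by Ambrosio, Stra and Trevisan \cite{AST}. Further exact asymptotics are due to Armegioiu, Goldman, Grotto and Trevisan \cite{AGGT}. Bin packing differs from these static problems in three ways. Decisions must be adapted, the constraint that an item fits is one-sided, and a bin may hold any number of items.

The mechanism behind \eqref{eq:main} can be described informally. An algorithm absorbs the randomness of the arrivals either in a \emph{stock} of bins waiting for a partner, or in a nonnegative \emph{flux} of bins filled with items that are slightly too small. Every dyadic scale between $n^{-1/2}$ and $1$ contributes to both. At a given point, the pair (flux, stock) is a planar martingale in the logarithm of the scale. The algorithm may choose its covariance, subject to a lower bound on the determinant. This is a control problem, whose Bellman equation is a parabolic Monge--Amp\`ere equation. The lower bound leads to a second such problem, for a random system of prices. Bins with three or more items are needed only to remove $O(\sqrt{n\log n})$ small items, but this changes the constant from at least $\gamma_2$ to $\gamma$.

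Several ingredients are borrowed. Building a test function scale by scale, and stopping when its gradient reaches a constraint, goes back to \cite{AKT}. Superadditive prices are the dual feasible functions of Lueker \cite{Lu}. Lemma \ref{lem:decr} is an online form of a classical fact on decreasing densities \cite{Lo,CL}. Balancing counts on a dyadic tree is in the spirit of \cite{K21}. Scale-by-scale renormalization in a critical dimension is familiar from homogenization \cite{CMOW,ABK}. The kernel in Lemma \ref{lem:profiles}(1) approximates the extremal of Carlson's inequality \cite{Ca}, and the use of the Gaussian isoperimetric profile in a Bellman function is due to Bobkov \cite{Bo}. Apart from Freedman's and Morrey's inequalities, the proofs are self-contained.

Section 2 fixes the notation and the problem. Section 3 contains two elementary lemmas and the explicit computations. In Section 4 we construct the adapted field and prove its diffusion approximation. Section 5 uses it to define a fluid model of the stock. Section 6 proves the lower bound, turns the fluid model into an algorithm, and concludes.

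\section{Preliminary}

\subsection{Probabilistic Setting and Notations}

An item is \emph{large} if $s_i>1/2$, and then we set $(\eps_i,y_i)=(+1,1-s_i)$. Otherwise it is \emph{small}, and $(\eps_i,y_i)=(-1,s_i)$. The variables $\eps_i,y_i$ are all independent, $\eps_i$ is a fair sign, and $y_i$ has density $2$ on $(0,1/2)$. Let $\F_i$ be generated by the first $i$ items and by any auxiliary randomness used up to step $i$. We write
\[
L_i=\log i,\qquad m(t)=\sqrt{t\log t},\qquad a_i=1/m(i),\qquad d(x)=\min(x,\tfrac12-x).
\]
The norm of $L^k(\Pp)$ is $\|\cdot\|_k$, and $A:A'$ is the trace of $AA'$. Constants $C,c$ may depend on $k$ and on the fixed parameters $\delta,\eta,x_0$ introduced later, but never on time. The index $i_0$ is large in terms of these parameters. When a logarithmic time $L$ is specified, an event is \emph{rare} if its probability is $O(L^{-k})$ for every $k$.

Fix a smooth $\vartheta\ge0$ supported in $[1/2,2]$ with $\sum_{r\in2^{\mathbb Z}}\vartheta(u/r)=1$ for $u>0$. Then $\int\vartheta(u)\,du/u=\log2$. Let $\phi$ and $\Phi$ be the standard normal density and distribution function, and let $\I=\phi\circ\Phi^{-1}$, so that $\I\I''=-1$. With $\lambda=2^{1/4}\pi^{-1/2}$,
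\begin{equation}\label{eq:gamma}
2\lambda\int_0^{1/2}\sqrt{\I(x)}\,dx=2\lambda\int_{-\infty}^0\phi^{3/2}=2\lambda(2\pi)^{-3/4}\sqrt{\pi/3}=\gamma .
\end{equation}

\subsection{Signed Sums}

A \emph{signed sum} is a finite sum $H=\sum_i\eps_ih_i$ in which $h_i$ is determined by $\F_{i-1}$ and $y_i$. Its terms are martingale differences. We say that it has \emph{variance at most $v$ and jumps at most $b$} if, surely, $\sum_i\E[h_i^2|\F_{i-1}]\le v$ and $|h_i|\le b$. Freedman's inequality \cite{Fr} then gives
\begin{equation}\label{eq:freedman}
\Pp(|H|>t)\le2\exp\Big(-\frac{t^2}{2v+bt}\Big),\qquad\text{hence}\qquad\|H\|_k\le C(\sqrt v+b).
\end{equation}

\begin{lemma}\label{lem:unif}
Let $H(z)$ be a signed sum depending on a point $z$ of a rectangle with sides at most $1$. Suppose that $H$ is $n^C$-Lipschitz, and that each $H(z)$ has variance at most $CL_n^{-5/4}$ and jumps at most $L_n^{-2}$. Then, for fixed $\eta>0$ and every $k$, $\Pp(\sup|H|>\eta)=O(n^{-k})$.
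\end{lemma}
\begin{proof}
At each point of a grid of polynomial size, \eqref{eq:freedman} gives $\Pp(|H|>\eta/2)\le2\exp(-cL_n^{5/4})$. Take a union bound.
\end{proof}

\subsection{The Packing Problem}\label{sec:problem}

An \emph{online algorithm} assigns item $i$ to a new bin, or to an existing bin with enough room. It may use $s_1,\ldots,s_i$ and randomness independent of the items. One algorithm serves for all $n$, so it does not know the length of the list. The \emph{level} of a bin is the total size of its contents.

A large item alone in its bin wastes $y_i$, and a small one wastes $1-y_i$. Counting the former positively and the latter negatively, a signed stock $\rho$ of such bins at position $x$ wastes
\[
h_x(\rho)=x\rho^++(1-x)\rho^- .
\]

\section{Basic Properties}

\begin{lemma}\label{lem:decr}
Let $S$ be a bounded nonincreasing probability density on $(0,1]$, and let $\eta>0$. There is an online algorithm whose expected waste on $k$ independent items of density $S$ is at most $\eta k+C$, for every $k\ge0$.
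\end{lemma}
\begin{proof}
Put $g_0=S$. Given $g_j\ge0$ nonincreasing on $(0,2^{-j}]$, let $S_j(x)=g_j(\max(x,2^{-j}-x))$ on this interval and $g_{j+1}=g_j-S_j$. Then $g_{j+1}$ is nonnegative, nonincreasing and supported in $(0,2^{-j-1}]$. Thus $S=\sum_jS_j$, with $S_j$ unimodal and symmetric about $2^{-j-1}$. Give an item of size $x$ the class $j$ with probability $S_j(x)/S(x)$.

Items of class at least $j_0$ are put in a single open bin, which is replaced when an item does not fit. They waste at most $2^{-j_0}k+1$. For a class $j<j_0$, cut bins into slots of length $2^{-j}$, and cut $(0,2^{-j}]$ into an odd number $M$ of equal cells. An item of cell $l$ joins a lone item of cell $M-l$ if there is one, and otherwise takes a new slot. A completed slot wastes at most $2/M$. If $p_l$ is the probability of class $j$ and cell $l$, symmetry and unimodality give
\[
p_M+\sum_{l<M}|p_l-p_{M-l}|=p_M+\sum_{l<M}|p_l-p_{l+1}|\le C/M .
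\]
So the expected number of lone items is at most $Ck/M+C\sqrt{Mk}$. Choose $j_0$ large, and then $M$ large.
\end{proof}

\begin{lemma}\label{lem:bang}
Let $D_t=D_{t-1}-2\beta_t\sgn D_{t-1}+\xi_t$ for $t_0<t\le n$. Here $\beta_t\in(0,1]$ is deterministic, and the $\xi_t$ are martingale differences with $|\xi_t|\le6$ and conditional variances at most deterministic numbers $v_t$. Then
\[
\E|D_n|\le\E|D_{t_0}|+C\big(1+\max_tv_t/\beta_t\big).
\]
\end{lemma}
\begin{proof}
Let $\kappa=c_0/(1+\max_tv_t/\beta_t)$, with $c_0$ a small absolute constant. Conditionally on the past, the mean of $\cosh\kappa D_t$ is at most $(1+C\kappa^2v_t)\cosh\kappa(|D_{t-1}|-2\beta_t)$, and $\kappa^2v_t\le c_0\kappa\beta_t$. Treating the cases $\kappa|D_{t-1}|\ge1$ and $\kappa|D_{t-1}|<1$ separately, we bound this by $(1-c\kappa\beta_t)\cosh\kappa D_{t-1}+C\kappa\beta_t$. Hence the mean of $\cosh\kappa D_n$, given the history up to $t_0$, is at most $\max(\cosh\kappa D_{t_0},C)$. Apply Jensen's inequality.
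\end{proof}

We shall use two families of kernels on the half-plane $\{(u,x):u>0\}$. In both, $c\in\R$ is a velocity and $\kappa>0$ is a rate of spreading.

\begin{lemma}\label{lem:profiles}
\begin{enumerate}[(1).]
\item For $\delta>0$ there is a smooth, even, compactly supported probability density $\varrho$ with $\int\varrho^2=\int x^2\varrho^2=:\nu$ and $|\nu-\frac1{2\pi}|\le\delta$. If $P$ is its distribution function and $G^{c,\kappa}(u,x)=P\big(\frac{x-cu}{\kappa u}\big)$, then, with $\nabla=(\p_u,\p_x)$,
\begin{equation}\label{eq:cov1}
u\int\nabla G^{c,\kappa}\otimes\nabla G^{c,\kappa}\,dx=\frac\nu\kappa\begin{pmatrix}c^2+\kappa^2&-c\\-c&1\end{pmatrix}.
\end{equation}
\item If $e^{c,\kappa}=\sqrt{(x-cu)^2+\kappa^2u^2}$ and $k=(\p_x\log e^{c,\kappa},-2\p_u\log e^{c,\kappa})$, then
\begin{equation}\label{eq:cov2}
u\int k\otimes k\,dx=\frac\pi\kappa\begin{pmatrix}1/2&c\\c&2(c^2+\kappa^2)\end{pmatrix}.
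\end{equation}
\end{enumerate}
Each positive definite matrix of determinant $\nu^2$ has the form \eqref{eq:cov1}, and each one of determinant $\pi^2$ has the form \eqref{eq:cov2}. In both cases $(c,\kappa)$ is a rational function of the entries.
\end{lemma}
\begin{proof}
For the Cauchy density both integrals in (1) equal $1/(2\pi)$. Truncate it smoothly, normalize, and dilate slightly to make the two integrals equal. With $w=(x-cu)/(\kappa u)$,
\[
\nabla G^{c,\kappa}=\frac{\varrho(w)}{\kappa u}\,(-c-\kappa w,\,1),\qquad
k=\frac{(w,\,2cw-2\kappa)}{\kappa u(1+w^2)} .
\]
Integrate, using $\int(1+w^2)^{-2}dw=\int w^2(1+w^2)^{-2}dw=\pi/2$. The last assertion is read off from the matrices.
\end{proof}

\begin{lemma}[Bellman functions]\label{lem:bellman}
\begin{enumerate}[(1).]
\item For $T,b>0$, $\rho\in\R$ and a standard normal $Z$, let
\[
V_x(T,b,\rho)=\E\,h_x\Big(\rho+\frac{\sqrt2\,T}{b}Z\Big),\qquad
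A^V(T,b,\rho)=\frac1{2T}\begin{pmatrix}b^2&-b\rho\\-b\rho&\rho^2+4T^2/b^2\end{pmatrix}.
\]
Then $V_x\ge h_x(\rho)$, $\det A^V=1$ and $\p_TV_x=\frac12A^V:D^2_{(b,\rho)}V_x$.
\item Fix $\delta>0$. For $\theta\in[0,1]$, $p>0$ and $0<q<1$, let $T=1+\delta-\theta$ and
\[
g(\theta,p,q)=\lambda\sqrt{p\,\I(q)/T},\qquad A^g=\frac g{2T}\big(-D^2_{(p,q)}g\big)^{-1}.
\]
Then $A^g$ is positive definite, $\det A^g=\pi^2g^4$, and $\p_\theta g=-\frac12A^g:D^2g=g/(2T)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The inequality is Jensen's. Since $h_x(\rho)=\frac12|\rho|+(x-\frac12)\rho$, it suffices to verify the equation for $V=\E|\rho+\sigma Z|$, where $\sigma=\sqrt2T/b$. With $\phi$ evaluated at $w=\rho/\sigma$,
\[
V_T=\frac{2\sigma\phi}T,\qquad V_{bb}=\frac{2\sigma\phi\,(w^2+2)}{b^2},\qquad V_{b\rho}=\frac{2w\phi}b,\qquad V_{\rho\rho}=\frac{2\phi}\sigma .
\]
Therefore $A^V:D^2V=\frac{\sigma\phi}T\,[(w^2+2)-2w^2+(w^2+2)]=2V_T$.

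(2) The Hessian of $\sqrt{p\I(q)}$ has negative first entry and determinant $-\I''/(8p)=1/(8p\I)$. So $-D^2g$ is positive definite, with determinant $\lambda^4/(8T^2g^2)=(2\pi Tg)^{-2}$. All the claims follow.
\end{proof}

\section{Adapted Multiscale Fields}\label{sec:field}

We measure time logarithmically and write $z=(\tau,x)$. Item $i$ is located at $z_i=(L_i,y_i)$, and its \emph{age} at $z$ is $u_i=\tau-L_i$. Put $\alpha=10^{-2}$. Let $\mathcal R_i$ be the set of $r\in2^{\mathbb Z}$ with
\[
i^{-1/2}L_i^{100}\le r\le L_i^{-100},
\]
and let $r_i^-$ and $r_i^+$ be its least and greatest elements. For $r\in\mathcal R_i$, set
\[
\theta_{i,r}=\frac{2\log(1/r)}{L_i}\in[0,1],\qquad Q_{i,r}=[rL_i^{-4},rL_i^{\alpha}]\times[-rL_i^\alpha,rL_i^\alpha].
\]

\subsection{Assumptions and Construction}

We are given a bounded Lipschitz map $X^0:\R\to\R^2$. For each $i>i_0$ we are also given an interval $\mathcal J_i\subset(0,1/2)$, a set $\mathcal D_i\subset\R^2$, and smooth \emph{pieces} $K_{i,r}(\cdot\,;\xi):\R^2\to\R^2$, indexed by $r\in\mathcal R_i$ and $\xi\in\R^2$.

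\begin{assumption}\textbf{\textup{(A).}}
The piece $K_{i,r}(\cdot\,;\xi)$ vanishes outside $Q_{i,r}$, and vanishes identically if $\xi\notin\mathcal D_i$. Moreover,
\[
|K_{i,r}|\le\frac{L_i^\alpha}r,\qquad|K_{i,r}(\cdot\,;\xi)-K_{i,r}(\cdot\,;\xi')|\le\frac{L_i^\alpha}r|\xi-\xi'|,\qquad|\nabla_{(u,x)}K_{i,r}|\le\frac{L_i^{10}}{r^2}.
\]
\end{assumption}

\begin{assumption}\textbf{\textup{(B).}}
There are matrices $A_i(\theta,\xi)$ with $|A_i|\le L_i^\alpha$ such that $K_i^\xi=\sum_{r\in\mathcal R_i}K_{i,r}(\cdot\,;\xi)$ satisfies
\[
\Big|u\int K^\xi_i\otimes K^\xi_i(u,x)\,dx-A_i(\theta,\xi)\Big|\le L_i^{-1/3}
\]
whenever $L_ir_i^-\le u\le r_i^+/L_i$ and $|\theta-2\log(1/u)/L_i|\le1/L_i$.
\end{assumption}

Define fields $X_j$ recursively by
\begin{equation}\label{eq:field}
X_j(z)=X^0(x)+\sum_{i_0<i\le j}a_i\eps_iK_i(z-z_i),\qquad
K_i=\one_{y_i\in\mathcal J_i}\sum_{r\in\mathcal R_i}\chi_{i,r}K_{i,r}(\cdot\,;\xi_{i,r}),
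\end{equation}
where
\[
\xi_{i,r}=X_{i-1}(L_i+r,y_i),\qquad
\chi_{i,r}=\one\Big\{\osc_{z_i+Q_{i,r}}X_{i-1}\le L_i^{-1/4}\Big\}.
\]
Thus each piece of a new item is chosen from the present forecast of the field at the place where the piece will act. The sum in \eqref{eq:field} is a signed sum. Only items of age at most $2\tau^{-99}$ contribute at $z$, and their terms satisfy
\begin{equation}\label{eq:jump}
a_i|K_i|\le2a_iL_i^\alpha/r_i^-\le L_i^{-100}.
\end{equation}

\subsection{Properties of the Field}

\begin{lemma}\label{lem:range}
Suppose that Assumption (A) holds. For all $j$ and $z$, either $X_j(z)=X^0(x)$, or $X_j(z)$ is within $2L_i^{-1/4}$ of $\mathcal D_i$, where $i\le j$ is the last index with $K_i(z-z_i)\ne0$.
\end{lemma}
\begin{proof}
For this $i$ and some $r$ we have $z\in z_i+Q_{i,r}$, $\chi_{i,r}=1$ and $\xi_{i,r}\in\mathcal D_i$. Hence $X_{i-1}(z)$ is within $L_i^{-1/4}$ of $\mathcal D_i$. Now use \eqref{eq:jump}.
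\end{proof}

\begin{lemma}\label{lem:osc}
Suppose that Assumption (A) holds. Let $L=L_j$, $j^{-1/2}\le r\le L^{-90}$, $x\in\R$, and
\[
Q^*(j,r,x)=[L+rL^{-10},L+rL^{10}]\times[x-rL^{10},x+rL^{10}].
\]
Then $\|\osc_{Q^*}X_j\|_k\le CL^{-1/3}$ for every $k$. In particular $\{\chi_{i,r}=0\}$ is rare for $L=L_i$, uniformly in $r$ and in the value of $y_i$.
\end{lemma}
\begin{proof}
Only pieces of scale $r'\ge uL_i^{-\alpha}$ act at age $u$. Summing the bounds of Assumption (A) over these scales gives deterministic majorants $\bar K$ of $|K_i|$ and $\bar K'$ of $|\nabla K_i|$ with
\begin{equation}\label{eq:envelope}
\int\bar K(u,x)^2dx\le\frac{CL_i^{4\alpha}}u,\qquad\int\bar K'(u,x)^2dx\le\frac{L_i^{22}}{u^3},\qquad a_i\bar K'\le\frac{L_i^{-80}}u .
\end{equation}
The contributing items have $i\sim j$, so their ages are spaced by about $1/j$, and $a_i^2\sim1/(jL)$. Let $H$ be the part of the sum in \eqref{eq:field} over a fixed set of items whose ages at $z$ lie in $[u,u']$, with $u\ge j^{-2/3}$. By \eqref{eq:freedman}, \eqref{eq:jump} and \eqref{eq:envelope},
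\begin{equation}\label{eq:moments}
\|H(z)\|_k\le CL^{2\alpha-1/2}\sqrt{\log(2u'/u)},\qquad\|\nabla H(z)\|_k\le CL^{11}/u .
\end{equation}

Split the sum into $H_1$, over items with $L_j-L_i\le rL^{60}$, and the rest $H_2$. We may take $k>2$. Morrey's inequality on $Q^*$ and \eqref{eq:moments} give $\|\osc_{Q^*}H_2\|_k\le CrL^{10}\cdot L^{11}/(rL^{60})$. For $H_1$, cut $Q^*$ into $O(L^{80})$ rectangles with sides comparable to $h=rL^{-30}$. On each of them, Morrey's inequality bounds $\sup|H_1|^k$ by $C$ times the average of $|H_1|^k+h^k|\nabla H_1|^k$. The ages involved lie in $[rL^{-10},2rL^{60}]$, so
\[
\Big\|\sup_{Q^*}|H_1|\Big\|_k\le CL^{80/k}\big(L^{2\alpha-1/2}\sqrt{\log L}+L^{-9}\big).
\]
This is at most $CL^{-1/3}$ for large $k$, and the bound for smaller $k$ follows. The oscillation of $X^0$ is $O(L^{-80})$. Finally $z_i+Q_{i,r}\subset Q^*(i-1,r,y_i)$, and $y_i$ is independent of $X_{i-1}$. Markov's inequality gives the last assertion.
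\end{proof}

\begin{prop}[Diffusion in the logarithm of the age]\label{prop:diff}
Suppose that Assumptions (A) and (B) hold. Let $z=(L,x)$ with $L$ large, and suppose that $[x-L^{-90},x+L^{-90}]\subset\mathcal J_i$ whenever $|L_i-L|\le2$. Let $i_*$ be the last index with $u_i\ge1$. For $i\ge i_*$ with $u_i\ge0$, put
\[
Y_i=X_i(z),\qquad\theta_i=\min\Big(1,\frac2L\log^+\frac1{u_i}\Big),\qquad\Delta_i=\theta_i-\theta_{i-1}.
\]
Then $Y$ is a martingale started at $X^0(x)$, and
\begin{equation}\label{eq:qv}
\E\big[(Y_i-Y_{i-1})^{\otimes2}\,\big|\,\F_{i-1}\big]=A_i(\theta_{i-1},Y_{i-1})\Delta_i+E_i,\qquad\sum_i\|E_i\|_k\le CL^{-1/4}.
\end{equation}
If $Y$ stays in a convex set $\mathcal C$, and $\Psi$ has derivatives of orders one to three bounded by $M$ on $[0,1]\times\mathcal C$, then for every $j$
\begin{equation}\label{eq:ito}
\E\Psi(\theta_j,Y_j)=\Psi(0,X^0(x))+\sum_{i_*<i\le j}\Delta_i\,\E\big[(\p_\theta\Psi+\tfrac12A_i:D^2\Psi)(\theta_{i-1},Y_{i-1})\big]+O(ML^{-1/4}).
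\end{equation}
\end{prop}
\begin{proof}
Write $u=u_i$, and let $K_{i}^{[y]}$ be the kernel $K_i$ obtained when $y_i=y$. The conditional covariance is
\[
\Gamma_i=2a_i^2\int K_i^{[y]}\otimes K_i^{[y]}(u,x-y)\,dy .
\]
By \eqref{eq:envelope}, $|\Gamma_i|\le CL^{4\alpha}a_i^2/u$, and $\Gamma_i=0$ unless $r_i^-L_i^{-4}\le u\le r_i^+L_i^\alpha$. So the indices with $u\notin[L_ir_i^-,r_i^+/L_i]$ contribute $O(L^{4\alpha-1}\log L)$ in total to $\sum\Gamma_i$. The same is true of $\sum A_i\Delta_i$.

For the other indices, $\Delta_i=(2a_i^2/u)(1+O(L^{-50}))$. A piece that acts at $z$ has scale $r\in[uL_i^{-\alpha},uL_i^4]$ and comes from some $y$ with $|y-x|\le uL_i^{4+\alpha}$. Hence $y\in\mathcal J_i$, and the box of this piece lies in $Q^*=Q^*(i-1,u,x)$. Let $O=\osc_{Q^*}X_{i-1}$. If $O\le L_i^{-1/4}$, all these pieces have $\chi_{i,r}=1$ and $|\xi_{i,r}-Y_{i-1}|\le O$. Assumption (A) then gives $|K_i^{[y]}-K_i^{Y_{i-1}}|\le O\bar K$ at $(u,x-y)$. By Assumption (B),
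\[
|E_i|\le C\Delta_i\Big(L^{-1/3}+L^{4\alpha}\big(O+\one\{O>L_i^{-1/4}\}\big)\Big).
\]
Lemma \ref{lem:osc} yields \eqref{eq:qv}. Formula \eqref{eq:ito} follows from Taylor's formula, since the increments of $Y$ and $\theta$ are $O(L^{-99})$.
\end{proof}

\section{Fluid Approximation of the Stock}

We now spread each item into a smooth bump which moves and widens with age. Fix $\delta>0$, and take $\varrho,P,\nu$ from Lemma \ref{lem:profiles}. Write
\[
\varrho_\sigma=\sigma^{-1}\varrho(\cdot/\sigma),\qquad\sigma_i^\pm=L_i^{-1/2}r_i^\pm,\qquad
\mu_t=\int_{L_{t-1}}^{L_t}m(e^\tau)\,d\tau\sim\sqrt{L_t/t}.
\]
Note that $\sum_{t\le n}\mu_t\sim2m(n)$. Spatial integrals in this section and the next are over $(0,1/2)$, unless they involve a single kernel.

\begin{prop}\label{prop:fluid}
Let $B>0$ and $R$ be Lipschitz functions on $[0,1/2]$. There are smooth random functions $\rho_t$ and $J_t^{\rm f}$, respectively $\F_t$- and $\F_{t-1}$-measurable and vanishing where $d(x)\le L_t^{-10}/2$, with the following properties.
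\begin{enumerate}[(1).]
\item $\rho_{i_0}=0$, and for $t>i_0$
\[
\rho_t-\rho_{t-1}=\p_xJ_t^{\rm f}+\one\{d(y_t)\ge L_t^{-10}\}\,\eps_t\,(\varrho_{\sigma_t^-}-\varrho_{\sigma_t^+})(\cdot-y_t).
\]
\item $\E J_t^{\rm f}=0$ and $|J_t^{\rm f}|+|\p_xJ_t^{\rm f}|\le t^C$. There is an event $\mathcal G_t\in\F_{t-1}$, with $\Pp(\mathcal G_t^c)=O(t^{-k})$ for every $k$, on which
\[
-(B+\delta/2)\mu_t\le J_t^{\rm f}\le L_t\mu_t,\qquad|\p_xJ_t^{\rm f}|\le1/8 .
\]
\item $\E\int|\rho_n|\le CL_nm(n)$ and $\E\int|\p_x\rho_n|\le CL_n^4m(n)/r_n^-$.
\item $\displaystyle\limsup_{n\to\infty}\E\int h_x\Big(R+\frac{\rho_n}{m(n)}\Big)dx\le\int V_x(\nu+\delta,B(x),R(x))\,dx$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1. Definition of the kernels.}
Within this step $L=L_i$ and $r^\pm=r_i^\pm$. Take smooth cutoffs $\vartheta_\pm(u)\in[0,1]$, of fixed shape on the scales $r^\pm$. The first, $\vartheta_-$, falls from $1$ to $0$ on $[r^-,2r^-]$, and $\vartheta_+$ rises from $0$ to $1$ on $[r^+/2,r^+]$. With $\vartheta_0=1-\vartheta_--\vartheta_+$, define a slowly spreading reference kernel
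\[
G_i^0(u,x)=\vartheta_-(u)P(x/\sigma_i^-)+\vartheta_0(u)P(L^2x/u)+\vartheta_+(u)P(x/\sigma_i^+).
\]
The two transitions each contribute $O(L^{-1/2})$ to $\iint(\p_uG_i^0)^2$, and the middle term contributes $O(L^{-2}\int_{r^-}^{r^+}du/u)$. So
\begin{equation}\label{eq:ref}
\iint(\p_uG_i^0)^2\,du\,dx\le CL^{-1/2},\qquad|\p_uG^0_i|\le C/u .
\end{equation}

Let $\alpha'=10^{-4}$, and for $l\ge1$ let
\[
\mathcal D(L,l)=\{(b,\rho):\ lL^{-\alpha'}\le b\le L^{\alpha'}/l,\ |\rho|\le L^{\alpha'}/l\}.
\]
Put $\mathcal D_i=\mathcal D(L,1)$. Let $\zeta_i$ be a $CL^{\alpha'}$-Lipschitz cutoff with values in $[0,1]$, supported in $\mathcal D_i$ and equal to $1$ on $\mathcal D(L,2)$. Put $T(\theta)=\nu(1-\theta)+\delta$. For $\xi\in\mathcal D_i$, choose $(c,\kappa)$ so that \eqref{eq:cov1} equals $\nu A^V(T(\theta_{i,r}),\xi)$, and set
\begin{align*}
G_{i,r}(u,x;\xi)&=\zeta_i(\xi)\,\vartheta(u/r)\,(G^{c,\kappa}-G_i^0)(u,x),\\
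K_{i,r}(u,x;\xi)&=\big(\p_uG_{i,r},\ \zeta_i(\xi)\vartheta(u/r)\p_xG^{c,\kappa}\big).
\end{align*}
On $\mathcal D_i$, the quantities $|c|$, $\kappa$, $1/\kappa$ and the first derivatives of $c,\kappa$ in $(\theta,\xi)$ are $O(L^{10\alpha'})$. Hence Assumption (A) holds.

Now let $Lr^-\le u\le r^+/L$. The weights $\vartheta(u/r)$ add up to one, and the values $\theta_{i,r}$ involved differ by $O(1/L)$. Moreover $\int(\p_uG_i^0)^2dx\le CL^{-2}/u$. So $K_i^\xi(u,\cdot)$ differs from $\zeta_i\nabla G^{c,\kappa}(u,\cdot)$, with parameters frozen at $\theta$, by at most $L^{-1/2}u^{-1/2}$ in $L^2(dx)$. By \eqref{eq:cov1}, Assumption (B) holds with $A_i=\nu\zeta_i^2A^V(T(\theta),\cdot)$.

Construct the field $X=(X^{(1)},X^{(2)})$ with $\mathcal J_i=\{d\ge L_i^{-10}\}$ and $X^0=(B,R)$, extended by constants. Define
\[
G_i=\one_{y_i\in\mathcal J_i}\Big(G_i^0+\sum_r\chi_{i,r}G_{i,r}(\cdot\,;\xi_{i,r})-P(x/\sigma_i^+)\Big).
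\]
This kernel vanishes for $u\ge2r^+$ and for $|x|\ge L^{-99}$. Finally, let
\begin{align*}
\rho_t(x)&=\sum_{i_0<i\le t}\eps_i\,\p_xG_i(L_t-L_i,x-y_i),\\
J^{\rm f}_t(x)&=\int_{L_{t-1}}^{L_t}\sum_{i_0<i<t}\eps_i\,\p_uG_i(\tau-L_i,x-y_i)\,d\tau .
\end{align*}
Item (1), the supports, and the first two claims of (2) are immediate.

\medskip\noindent\textbf{Step 2. Proof of (2) and (3).}
Let $L=L_t$ and $\tau\in[L_{t-1},L_t]$. For $y_i\in\mathcal J_i$ we have $\p_uG_i=\p_uG_i^0+K_i^{(1)}$. The integrand of $J_t^{\rm f}$ is therefore $m(e^\tau)\,(X_{t-1}^{(1)}-B+H)$, where
\[
H=\sum_i\eps_i\one_{y_i\in\mathcal J_i}\Big[\frac{\p_uG_i^0}{m(e^\tau)}+\Big(\frac1{m(e^\tau)}-a_i\Big)K_i^{(1)}\Big].
\]
For contributing items, $m(e^\tau)a_i=1+O(L^{-99})$. By \eqref{eq:ref}, \eqref{eq:jump} and \eqref{eq:envelope}, $H$ has variance at most $CL^{-3/2}$ and jumps at most $L^{-90}$.

Similarly, $\p_x\p_uG_i$ vanishes for $u<r_i^-/2$, and it is $O(L^{10}u^{-2})$ on a set of width $O(L^\alpha u)$. So $t^{-1}\sum\eps_i\p_x\p_uG_i$ has variance and jumps at most $CL^{21}/(t(r_t^-)^2)\le L^{-100}$.

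Let $\mathcal G_t$ be the event that these two sums are at most $\min(\delta/2,1/16)$ in absolute value, for all $\tau\in[L_{t-1},L_t]$ and all $x$. Lemma \ref{lem:unif} bounds $\Pp(\mathcal G_t^c)$. By Lemma \ref{lem:range}, $0<X^{(1)}\le CL^{\alpha'}$. This proves (2).

Every bump occurring in $G_i(u,\cdot)$ has width at least $cL_i^{-2}\max(u,r_i^-)$. Orthogonality of the terms gives $\|\rho_n(x)\|_2\le CL_nm(n)$ and $\|\p_x\rho_n(x)\|_2\le CL_n^4m(n)/r_n^-$, which proves (3).

\medskip\noindent\textbf{Step 3. The cutoffs rarely act.}
Let $L=L_n$ and $z=(L,x)$, with $d(x)\ge L^{-9}$, so that Proposition \ref{prop:diff} applies. By Lemma \ref{lem:range}, $Y$ stays in the rectangle
\[
\mathcal C=[L^{-\alpha'}/2,2L^{\alpha'}]\times[-2L^{\alpha'},2L^{\alpha'}].
\]
For even $k\ge4$, let $\Psi=b^k+b^{-k}+\rho^k$. The formula for $A^V$ gives $A_i:D^2\Psi\le C\Psi$. On $\mathcal C$ we also have $|D^2\Psi|+|D^3\Psi|\le CL^{3\alpha'}\Psi$. By Taylor's formula, \eqref{eq:jump} and \eqref{eq:qv},
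\[
\Psi(Y_j)\exp\Big(-C\sum_{i\le j}\big(\Delta_i+L^{3\alpha'}|E_i|\big)\Big)
\]
is a supermartingale. The event $\sum|E_i|>L^{-1/5}$ is rare by \eqref{eq:qv}. Outside $\mathcal D(L,4)$ we have $\Psi\ge cL^{k\alpha'}$. Since $k$ is arbitrary, the maximal inequality shows that
\begin{equation}\label{eq:exit}
\text{the event that $Y$ ever leaves $\mathcal D(L,4)$ is rare.}
\end{equation}

\medskip\noindent\textbf{Step 4. Proof of (4).}
Keep $z$ as in Step 3, and apply \eqref{eq:ito} to $\Psi=V_x(T(\theta),\cdot)$. We may take $M=CL^{1/10}$. By Lemma \ref{lem:bellman}(1), the drift vanishes where $\zeta_i=1$, and \eqref{eq:exit} disposes of the remaining event. Since $\theta_n=1$,
\begin{equation}\label{eq:costX}
\E h_x(X_n^{(2)}(z))\le\E V_x(\delta,X_n(z))=V_x(\nu+\delta,B(x),R(x))+o(1),
\end{equation}
uniformly in $x$.

It remains to compare $X_n^{(2)}(z)$ with $R+\rho_n/m(n)$. Replacing $1/m(n)$ by $a_i$ in the terms of $\rho_n/m(n)$ causes an error $o(1)$ in $L^2(\Pp)$. After this replacement, the difference is the signed sum with terms $a_i\eps_i$ times
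\[
\Big(1-\sum_r\chi_{i,r}\zeta_i(\xi_{i,r})\vartheta(u/r)\Big)\p_xG_i^0-\varrho_{\sigma_i^+}.
\]
The parts involving $\varrho_{\sigma_i^-}$ and $\varrho_{\sigma_i^+}$ vanish for $u\ge2r_i^-$ and $u\ge2r_i^+$ respectively. Their contribution to the second moment is at most $CL^{-1}\cdot L^{1/2}$.

The part involving $\vartheta_0$ has squared $L^2(dx)$ norm at most $CL^2/u$, and it lives on $[r_i^-,r_i^+]$, where $\sum_r\vartheta(u/r)=1$. It vanishes for all values of $y_i$ if $Y_{i-1}\in\mathcal D(L,4)$ and the oscillation of $X_{i-1}$ on $Q^*(i-1,u,x)$ is at most $L_i^{-1/4}$. These conditions fail only on a rare event, by \eqref{eq:exit} and Lemma \ref{lem:osc}. So the difference tends to zero in $L^2(\Pp)$, uniformly in $x$.

The set $\{d<L^{-9}\}$ contributes $O(L^{-8})$, by the pointwise bound at the end of Step 2. Integrating \eqref{eq:costX} proves (4).
\end{proof}

\section{The Optimal Waste}

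\subsection{Lower Bound}

\begin{theorem}\label{thm:lower}
Every online algorithm satisfies $\limsup_n\E W_n/m(n)\ge\gamma$. If it puts at most two items in each bin, then $\limsup_n\E W_n/m(n)\ge\gamma_2$.
\end{theorem}

\begin{proof}
Fix $\delta\in(0,1/10)$ and put $\mathcal J=[2\delta,\frac12-\delta]$. For general algorithms, let $f^0(x)=(x-\delta)^+/(1-2\delta)$ on $[0,1/2]$. For algorithms with two items per bin, define $f^0$ instead by
\[
\int_0^{f^0(x)}\I=\frac{x}{2\sqrt\pi}.
\]
In both cases $f^0$ is nondecreasing, $f^0(0)=0$ and $f^0(1/2)=1/2$. For the second case, note that $\int_0^{1/2}\I=1/(4\sqrt\pi)$.

\medskip\noindent\textbf{Step 1. Construction of the prices.}
Let $X^0=((f^0)',f^0)$ on $[3\delta/2,(1-\delta)/2]$, extended by constants. Let $\mathcal S=(0,\infty)\times(0,1)$. For small $\eta>0$, take a smooth $\zeta:\R^2\to[0,1]$ with compact support $\mathcal D\subset\mathcal S$, equal to $1$ on $[\eta,1/\eta]\times[\eta,1-\eta]$. Let $\Lambda(s)=\int_s^\infty\vartheta(s')\,ds'/s'$, so that $\Lambda=\log2$ near $0$. Let $\omega$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

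For $\xi\in\mathcal D$, choose $(c,\kappa)$ so that \eqref{eq:cov2} equals $A^g/g^2$ at $(\theta_{i,r},\xi)$. This is possible by Lemma \ref{lem:bellman}(2), and $(c,\kappa)$ stays in a compact subset of $\R\times(0,\infty)$. Set
\[
F_{i,r}(u,x;\xi)=\zeta(\xi)\,g(\theta_{i,r},\xi)\,\Lambda\big(e^{c,\kappa}(u,x)/r\big),\qquad
K_{i,r}=\omega(L_i^4u/r)\,\big(-\p_xF_{i,r},\,2\p_uF_{i,r}\big).
\]
Assumption (A) holds with $\mathcal D_i=\mathcal D$.

To check Assumption (B), note that $\sum_{r\in2^{\mathbb Z}}\nabla\Lambda(e/r)=-\nabla\log e$. At an age $u\in[L_ir_i^-,r_i^+/L_i]$, the scales below $r_i^-$ do not act. The scales $r\ge L_iu$ have total $L^2(dx)$ norm $O((L_iu)^{-1/2})$. On the remaining scales $\omega=1$ and $\theta_{i,r}=\theta+O(\log L_i/L_i)$. By \eqref{eq:cov2}, Assumption (B) holds with $A_i=\zeta^2A^g$.

Construct $X$ with $\mathcal J_i=\mathcal J$, and let $F_i=\one_{y_i\in\mathcal J}\sum_r\chi_{i,r}F_{i,r}(\cdot\,;\xi_{i,r})$. For $\tau\ge L_j$, define
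\[
f_j(\tau,x)=f^0(x)-\sum_{i_0<i\le j}a_i\eps_iF_i(\tau-L_i,x-y_i)\qquad(0\le x\le1/2),
\]
and extend by $f_j(\tau,1-x)=1-f_j(\tau,x)$. On $[0,1/2]$, the sum is supported in $[3\delta/2,(1-\delta)/2]$.

On that interval, the pair $(\p_xf_j,\,f_j-2\p_\tau f_j)$ differs from $X_j$ by two signed sums. The first is $(0,f_j-f^0)$, with variance $O(L_j^{-100})$. The second comes from the factors $1-\omega$. Each scale contributes variance $O(L_j^{-5})$ to it, and there are $O(L_j)$ scales, so its variance is $O(L_j^{-3})$. Both sums have jumps at most $L_j^{-90}$. By Lemma \ref{lem:range}, $X_j$ stays in a fixed compact subset of $\mathcal S$.

Lemma \ref{lem:unif} therefore gives events $\mathcal G_j$, with $\Pp(\mathcal G_j^c)=O(j^{-k})$ for every $k$, on which
\begin{equation}\label{eq:prices}
f_j(\tau,\cdot)\text{ is nondecreasing},\qquad0\le f_j-2\p_\tau f_j\le1,\qquad|f_j-f^0|\le\delta/3
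\end{equation}
for all $\tau\in[L_j,L_{j+1}]$. By symmetry, \eqref{eq:prices} holds on all of $[0,1]$. In particular $0\le f_j\le1$.

For the first choice of $f^0$, the function $f=f_j(\tau,\cdot)$ is superadditive on $\mathcal G_j$:
\begin{equation}\label{eq:super}
f(s+s')\ge f(s)+f(s')\qquad(s,s'\ge0,\ s+s'\le1).
\end{equation}
If $\min(s,s')\le\delta$, this is monotonicity, since $f=0$ on $[0,\delta]$. If $s+s'\ge1-\delta$, then $f(s+s')=1=f(s)+f(1-s)\ge f(s)+f(s')$. In the remaining case, $f^0(s+s')-f^0(s)-f^0(s')=\delta/(1-2\delta)$, which absorbs the three errors of size $\delta/3$.

\medskip\noindent\textbf{Step 2. A potential inequality.}
Define
\[
U_j(\tau)=e^{-\tau/2}\sum_{\text{bins after $j$ items}}\big(1-f_j(\tau,\text{level})\big).
\]
For algorithms with two items per bin, sum only over bins holding one item. We pass from $U_{j-1}(L_{j-1})$ to $U_j(L_j)$ in three moves.
\begin{enumerate}[(i).]
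\item Let $\tau$ increase to $L_j$. On $\mathcal G_{j-1}$ the potential does not increase, because
\[
\p_\tau\big[e^{-\tau/2}(1-f)\big]=-\tfrac12e^{-\tau/2}\big(1-(f-2\p_\tau f)\big)\le0 .
\]
\item Replace $f_{j-1}$ by $f_j$, keeping the old bins. The change is $\eps_j$ times a function of $\F_{j-1}$ and $y_j$, so it has mean zero.
\item Place item $j$. On $\mathcal G_j$ the change is at most $j^{-1/2}\big(N_j-N_{j-1}-f_j(L_j,s_j)\big)$. For a new bin this is an equality. For an old bin it follows from \eqref{eq:super}. With two items per bin, it follows instead from $f(s)+f(s')\le1$ for $s+s'\le1$.
\end{enumerate}
All these quantities are polynomially bounded in $j$, so the events $\mathcal G_j^c$ contribute $O(1)$ in total. Also $U_n(L_n)\ge0$ on $\mathcal G_n$.

By symmetry, $f_{j-1}(L_j,\cdot)$ has integral $1/2=\E s_j$ over $[0,1]$. Whether item $j$ is large or small, its own term raises its price by $a_jF_j(0,0)$. We obtain
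\begin{equation}\label{eq:potential}
\sum_{j\le n}j^{-1/2}\,(\E W_j-\E W_{j-1})\ \ge\ \sum_{i_0<j\le n}j^{-1/2}a_j\,\E F_j(0,0)-C .
\end{equation}

\medskip\noindent\textbf{Step 3. Estimate of the gain.}
We have
\[
F_j(0,0)=\one_{y_j\in\mathcal J}\,\log2\sum_{r\in\mathcal R_j}\chi_{j,r}\,(\zeta g)(\theta_{j,r},\xi_{j,r}).
\]
Condition on $y_j=y$, at distance at least $L_j^{-80}$ from the complement of $\mathcal J$. Then $\xi_{j,r}$ is the value $Y_{j-1}$ of the martingale of Proposition \ref{prop:diff} at $z=(L_j+r,y)$, and $\theta_{j-1}=\theta_{j,r}+o(1)$. By Lemma \ref{lem:bellman}(2),
\[
\p_\theta g+\tfrac12\zeta^2A^g:D^2g=(1-\zeta^2)\frac g{2T}\ge0 .
\]
So \eqref{eq:ito} gives $\E g(\theta_{j,r},\xi_{j,r})\ge g(0,X^0(y))-o(1)$.

Write $\xi_{j,r}=(p,q)$, so that $\E p=(f^0)'(y)$. Where $\zeta<1$ we have $p<\eta$, $p>1/\eta$ or $\I(q)<\I(\eta)$. Hence
\[
\E[(1-\zeta)g]\le C\,\E\big[\sqrt\eta+p\sqrt\eta+\sqrt{p\,\I(\eta)}\big]\le\epsilon_\eta,
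\]
where this $C$ does not depend on $\eta$, and $\epsilon_\eta\to0$ as $\eta\to0$ for fixed $\delta$.

The event $\chi_{j,r}=0$ is rare, $|\mathcal R_j|\log2\sim L_j/2$, and $y_j$ has density $2$. Therefore
\[
\E F_j(0,0)\ge L_j\big(\Theta-\epsilon_\eta-o(1)\big),\qquad
\Theta=\frac\lambda{\sqrt{1+\delta}}\int_{\mathcal J}\sqrt{(f^0)'\,\I(f^0)}\,dy .
\]

\medskip\noindent\textbf{Step 4. Conclusion.}
Suppose that $\E W_j\le\gamma'm(j)$ for all large $j$, and let $\Sigma_n=\sum_{j\le n}\sqrt{L_j}/j$, which is of order $L_n^{3/2}$. Summation by parts bounds the left side of \eqref{eq:potential} by $(\gamma'/2+o(1))\Sigma_n$. The right side is at least $(\Theta-\epsilon_\eta-o(1))\Sigma_n$. Letting $\eta\to0$ gives $\gamma'\ge2\Theta$.

Now let $\delta\to0$. For the first choice of $f^0$, $2\Theta\to\gamma$ by \eqref{eq:gamma}. For the second, $(f^0)'\I(f^0)=1/(2\sqrt\pi)$, and $2\Theta\to\lambda(2\sqrt\pi)^{-1/2}=\gamma_2$.
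\end{proof}

\subsection{Upper Bound and the Main Theorem}

\begin{theorem}\label{thm:upper}
For every $\gamma'>\gamma$ there is an online algorithm with $\limsup_n\E W_n/m(n)\le\gamma'$.
\end{theorem}

\begin{proof}
\textbf{Step 1. Choice of the mean flux and stock.}
For $0<x\le1/2$, let $w=-\Phi^{-1}(x)\ge0$ and
\[
B_*(x)=\frac\lambda2\sqrt{\phi(w)},\qquad\sigma(x)=\frac{2B_*(x)}{\phi(w)},\qquad R_*(x)=\sigma(x)\,w .
\]
Then $\sigma=\sqrt2/(2\pi B_*)$. Since $\Phi(-w)=x$, we have $\E h_x(w+Z)=\phi(w)$. Therefore $V_x(\frac1{2\pi},B_*,R_*)=2B_*$, and by \eqref{eq:gamma}
\begin{equation}\label{eq:total}
\int\Big(2B_*+V_x\big(\tfrac1{2\pi},B_*,R_*\big)\Big)dx=4\int B_*=\gamma .
\end{equation}
Moreover $B_*'=\frac\lambda4w\,\phi(w)^{-1/2}$ is decreasing in $x$, and $R_*=4B_*'$.

Fix a small $x_0>0$, and put $B(x)=B_*(\max(x,x_0))$ and $R(x)=R_*(\max(x,x_0))$. The function
\[
S=R/2-B'
\]
equals $2B_*'(x_0)$ on $(0,x_0)$ and $B_*'$ on $(x_0,1/2)$. It is thus bounded, nonnegative and nonincreasing. Fix also $\delta,\eta>0$, and take $\rho_t,J_t^{\rm f},\mathcal G_t$ from Proposition \ref{prop:fluid}.

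\medskip\noindent\textbf{Step 2. Rounding.}
The first $i_0$ items get bins of their own. For $t>i_0$, let $\ell_t$ be the largest power of $2$ not exceeding $L_t^{1/4}t^{-1/2}$. Replace $s_t$ by $s_t+\ell_t$ modulo $1$. If this wraps around, put the real item in a bin of its own and treat the modified item as a dummy of real size zero.

The modified sizes are again independent and uniform. From now on $(\eps_t,y_t)$, the fluid model and the waste refer to them. This changes $\E W_n$ by at most $\sum_{t\le n}\ell_t=O(\sqrt n\,L_n^{1/4})$. A real item is smaller than its modified size by $\ell_t$.

At time $t$, the \emph{cells} are the dyadic subintervals of $(0,1/2)$ of length $\ell_t$. The \emph{nodes} are the longer dyadic subintervals, including $(0,1/2)$. For a node $I$, let $D_I(\cdot)$ be the mass of its left half minus the mass of its right half. Let $\Lambda_I$ be the tent function of height one on $I$. Then $D_I(\Lambda_I')=2$, and $D_{I'}(\Lambda_I')=0$ for $I'\ne I$. Call $I$ \emph{intermediate} if $t^{-1/2}L_t^{200}\le|I|\le L_t^{-200}$. Put
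\[
\beta_I(t)=\begin{cases}t^{-1/2}L_t^{-2}&\text{if $I$ is intermediate},\\t^{-1/2}&\text{otherwise.}\end{cases}
\]
Only $O(\log L_t)$ generations of nodes are not intermediate.

\medskip\noindent\textbf{Step 3. The algorithm.}
Each waiting item is alone in its bin and is attached to a cell. The items attached to one cell are all large or all small. Let $\mathcal N_t$ be their signed count, with large items counted positively. When $\ell_t$ halves, the items of each cell are shared as evenly as possible between its two halves. On unions of cells, define the discrepancy
\[
\mathcal Z_t=\mathcal N_t-(M_tR+\rho_t+\mathcal E_t)\,dx,\qquad M_t=\frac12\sum_{i_0<i\le t}\mu_i,\qquad\mathcal E_t=-\sum_{i_0<i\le t}\one_{\mathcal G_i^c}\,\p_xJ^{\rm f}_i .
\]
Here $M_t\sim m(t)$, and $\E\int|\mathcal E_t|\le C$ by Proposition \ref{prop:fluid}(2). Before item $t$ arrives, form the flux $J_t=J_t^0+\one_{\mathcal G_t}J_t^{\rm f}+J_t^{\rm c}$, where
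\[
J_t^0=\min\big(\mu_t(B+\delta),\,d/8\big),\qquad J_t^{\rm c}=-\sum_I\beta_I(t)\sgn\big(D_I(\mathcal Z_{t-1})\big)\Lambda_I .
\]
We have $|J_t^{\rm c}|\le Ct^{-1/2}\log L_t=o(\mu_t)$ and $|\p_xJ^{\rm c}_t|\le Ct^{-1/2}/\ell_t=o(1)$. Also $J_t^{\rm c}$ vanishes at the endpoints, and $J_t^0=\mu_t(B+\delta)$ on the support of $J_t^{\rm f}$. Proposition \ref{prop:fluid}(2) then shows that
\[
0\le J_t\le CL_t\mu_t,\qquad|\p_xJ_t|\le3/8,\qquad J_t(0)=J_t(1/2)=0 .
\]
Let $k_t=\mu_tB'-\p_xJ_t^0$. It is supported within $C\mu_t$ of the endpoints. On its support it equals $-1/8$ near $0$, and it lies in $[1/8,1/4]$ near $1/2$. Item $t$, with $y=y_t$, is treated as follows.
\begin{enumerate}[(a).]
\item If it is small, then with probability $\mu_tS(y)$ it is sent to a separate copy of the algorithm of Lemma \ref{lem:decr}, for the density proportional to $S$. With a further probability $k_t^+(y)$ it is sent to a stream packed two to a bin. Otherwise it is \emph{kept}, with label $y'=y$.
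\item If it is large, then with probability $k_t^-(y)$ it gets a bin of its own. Otherwise it is \emph{kept}, with the label $y'$ defined by
\[
H(y')+J_t(y')=H(y),\qquad H(x)=\int_0^x(1-k_t^-).
\]
Both $H$ and $H+J_t$ have slope at least $1/2$, and they agree at the endpoints. So $y'$ is well defined and $0\le y-y'\le CL_t\mu_t$.
\item A kept item joins a waiting item of the opposite kind attached to the cell of $y'$, if there is one. Otherwise it opens a bin and is attached to that cell.
\end{enumerate}

This packing is feasible. If items $i<t$ are joined in (c), both labels lie in the cell to which item $i$ was first attached. They differ by at most $\ell_i$, so the two modified sizes add up to at most $1+\ell_i$. Either item $i$ is a dummy, or its real size is smaller by $\ell_i$.

Given $\F_{t-1}$, the label of a kept large item has sub-probability density $1-k_t^-+\p_xJ_t$. That of a kept small item has density $1-\mu_tS-k_t^+$. Consequently
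\begin{align}
\E\big[\one_{\rm kept}\,(y-y')\,\big|\,\F_{t-1}\big]&=\int J_t,\label{eq:shift}\\
\E\big[\one_{\rm kept}\,\eps_t\delta_{y'}\,\big|\,\F_{t-1}\big]&=\big(\tfrac12\mu_tR+\one_{\mathcal G_t}\p_xJ_t^{\rm f}+\p_xJ_t^{\rm c}\big)\,dx .\label{eq:drift}
\end{align}

\medskip\noindent\textbf{Step 4. The discrepancy is small.}
By \eqref{eq:drift} and Proposition \ref{prop:fluid}(1),
\[
\mathcal Z_t-\mathcal Z_{t-1}=\p_xJ_t^{\rm c}\,dx+\mathfrak n_t-\E[\mathfrak n_t|\F_{t-1}],
\]
where
\[
\mathfrak n_t=\eps_t\Big(\one_{\rm kept}\,\delta_{y'}-\one\{d(y)\ge L_t^{-10}\}(\varrho_{\sigma_t^-}-\varrho_{\sigma_t^+})(\cdot-y)\,dx\Big).
\]
Thus each $D_I(\mathcal Z_t)$ obeys the recursion of Lemma \ref{lem:bang}. Labels have bounded densities, so we may always take $v_t=C|I|$.

If $I$ is intermediate and $d\ge2L_t^{-10}$ on $I$, we may take $v_t=C|I|L_t^{-100}$. Indeed, $D_I(\one_{\rm kept}\delta_{y'}-\varrho_{\sigma_t^-}(\cdot-y))$ vanishes unless $y$ is within $Cr_t^-$ of an endpoint or the midpoint of $I$, or $y\in I$ and the item is not kept. This has probability at most $C(r_t^-+\mu_t|I|)\le C|I|L_t^{-100}$. The term $D_I(\varrho_{\sigma_t^+}(\cdot-y))$ is $O((|I|/\sigma_t^+)^2)$ on a set of probability $O(\sigma_t^+)$, so its second moment is smaller still.

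Hence an intermediate generation has $\sum_Iv_t\le CL_t^{-10}$, and any generation has $\sum_Iv_t\le C$. The same bounds hold for maxima over $t\in[N,2N]$, taken separately over the times at which the generation is or is not intermediate. It follows that
\[
\sum_I\max_{N\le t\le2N}\frac{v_t}{\beta_I(t)}\le C\sqrt N\big(\log L_N+L_N^{-7}\big).
\]

Now consider a generation of nodes created at time $t$. Even sharing gives $|D_I(\mathcal N)|\le1$ for each of them. By Proposition \ref{prop:fluid}(3), their initial values satisfy
\[
\sum_I\E|D_I(\mathcal Z)|\le C\big(\ell_t^{-1}+\ell_tL_t^4m(t)/r_t^-+1\big)\le C\sqrt t .
\]
The creation times grow geometrically, and there are $O(\sqrt n)$ nodes at time $n$. The total mass of $\mathcal Z_t$ is a martingale with bounded increments. Expanding $\mathcal Z_n$ in Haar functions and applying Lemma \ref{lem:bang}, we get
\begin{equation}\label{eq:disc}
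\E\sum_{\text{cells }I}|\mathcal Z_n(I)|\le\E|\mathcal Z_n((0,\tfrac12))|+\sum_{\text{nodes }I}\E|D_I(\mathcal Z_n)|\le C\sqrt n\log L_n=o(m(n)).
\end{equation}

\medskip\noindent\textbf{Step 5. The waste.}
The items removed with probabilities $k_t^\pm$ have sizes within $C\mu_t$ of $1/2$ or of $1$, and they occur with probability $O(\mu_t)$. Their expected waste is $O(1+\sum_{t\le n}\mu_t^2)=O(L_n^2)$.

The items sent to Lemma \ref{lem:decr} are, given their number, independent with density proportional to $S$. Their expected number is $(2+o(1))m(n)\int S$. They waste at most $\eta$ times this, plus a constant.

Among the kept items, charge $y-y'+\ell_t$ to item $t$. This pays for the completed pairs. What remains of the waste of the waiting items is at most $\sum_Ih_{x_I}(\mathcal N_n(I))$, where $x_I$ is the midpoint of the cell $I$. By \eqref{eq:shift} and Proposition \ref{prop:fluid}(2), the expected charge is at most
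\[
(2+o(1))\,m(n)\int(B+\delta)\,dx .
\]
The function $h_x$ is convex, positively homogeneous and $1$-Lipschitz, and $|h_x(\rho)-h_{x'}(\rho)|\le|x-x'||\rho|$. By \eqref{eq:disc} and Proposition \ref{prop:fluid}(3),
\[
\E\sum_Ih_{x_I}(\mathcal N_n(I))\le m(n)\,\E\int h_x\Big(R+\frac{\rho_n}{m(n)}\Big)dx+o(m(n)).
\]
Proposition \ref{prop:fluid}(4) now gives
\[
\limsup_{n\to\infty}\frac{\E W_n}{m(n)}\le\int\Big(2(B+\delta)+V_x(\nu+\delta,B,R)+2\eta S\Big)dx .
\]
As $\delta,\eta\to0$, the right side tends to $\int\big(2B+V_x(\frac1{2\pi},B,R)\big)dx$. On $(x_0,1/2)$ the integrand is that of \eqref{eq:total}. On $(0,x_0)$ it is at most $6B_*(x_0)$, because $h_x\le2h_{x_0}$ there. Choosing $x_0$ small completes the proof.
\end{proof}

Theorems \ref{thm:lower} and \ref{thm:upper} together give the result announced in the introduction.

\begin{theorem}\label{thm:main}
For independent item sizes uniform on $[0,1]$,
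\[
\inf_{\text{\rm online algorithms}}\ \limsup_{n\to\infty}\frac{\E W_n}{\sqrt{n\log n}}=\sqrt{\frac23}\;\pi^{-3/4}.
\]
Over algorithms that put at most two items in each bin, the infimum is at least $2^{-1/4}\pi^{-3/4}$, which is strictly larger.
\end{theorem}

\begin{remark}
We do not claim that a single algorithm attains the infimum. The algorithm above is randomized and purely asymptotic: the index $i_0$ is far beyond any practical list length.
\end{remark}

\end{document}
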